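# Sampling Hamilton cycles in sparse expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of generating a random Hamilton cycle of a given sparse graph. Let $G$ be a $d$-regular graph or digraph on $n$ vertices whose second singular value is at most $(1-\gamma)d$, where $d\ge(\gamma^{-1}\log n)^{50}$. We show that a Hamilton cycle of $G$ can be sampled to within total variation distance $\varepsilon$ of uniform, in time polynomial in $n$ and $\log(1/\varepsilon)$. The algorithm applies simulated tempering to a switch chain on cycle covers without short cycles. It also handles arc weights, and it yields a fully polynomial randomised approximation scheme for the number of Hamilton cycles.

## 1 Introduction

A cycle cover of a digraph is a permutation which sends each vertex to one of its out-neighbours. Cycle covers are the perfect matchings of a bipartite graph, so they can be sampled in polynomial time [14]. A natural way to sample a Hamilton cycle is therefore to draw cycle covers (or 2-factors, in an undirected graph) until a connected one appears.

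Dyer, Frieze and Jerrum [6] proved that this approach succeeds for graphs of minimum degree at least $(1/2+\alpha)n$, for fixed $\alpha>0$. Frieze and Suen [9] used it for almost all digraphs, and Frieze, Jerrum, Molloy, Robinson and Wormald [8] for random regular graphs of fixed degree. In each case the main step is to show that an inverse polynomial fraction of the covers are connected.

The usual deterministic substitute for a sparse random graph is a spectral expander, and here there are two obstacles. An expander may have many short cycles, so we cannot expect a random cover to be connected with inverse polynomial probability. Moreover, fixing edges one at a time eventually destroys the expansion, so the standard reduction from sampling to counting is unavailable.

We overcome both obstacles by working with covers that have no short cycles. Section 3 shows that these can be sampled by a Markov chain, and Section 4 shows that an inverse polynomial fraction of them are connected.

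Write $J$ for the $n\times n$ matrix with every entry $1/n$, and $\|\cdot\|$ for the spectral norm. For $0<\gamma\le1$, call a doubly stochastic matrix $P$ *$(d,\gamma)$-expanding* if its entries are at most $1/d$ and $\|P-J\|\le1-\gamma$. The *weight* of a permutation $\pi$ of $[n]$ is $w(\pi)=\prod_uP(u,\pi(u))$, and $\operatorname{ham}(P)$ is the total weight of the $n$-cycles. Logarithms are natural.

**Theorem 1.1.** *There is a constant $n_0$ with the following property. Let $P$ be a rational $(d,\gamma)$-expanding matrix of order $n\ge n_0$, with*
$$d\ge(\gamma^{-1}\log n)^{50}.$$
*Then $\operatorname{ham}(P)>0$, and there are randomised algorithms which, given $P$, $\gamma$ and $\varepsilon\in(0,1)$, do the following.*

1. *Sample from the distribution $w(\pi)/\operatorname{ham}(P)$ on $n$-cycles, with total variation error at most $\varepsilon$, in time polynomial in the input size and $\log(1/\varepsilon)$.*
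2. *Estimate $\operatorname{ham}(P)$ within a factor $1\pm\varepsilon$, with probability at least $3/4$, in time polynomial in the input size and $1/\varepsilon$.*

If $A$ is the adjacency matrix of a $d$-regular graph or digraph with second singular value at most $(1-\gamma)d$, then $A/d$ is $(d,\gamma)$-expanding. All Hamilton cycles then have the same weight. (In an undirected graph each one appears with two orientations.) So for large $n$ we obtain an almost uniform sampler for, among others:

- all regular graphs and digraphs with $\gamma$ constant and $d\ge(\log n)^{51}$, such as non-bipartite Ramanujan graphs of these degrees, Paley graphs and Paley tournaments;
- sublinear expanders with $\gamma=(\log n)^{-2}$ and $d\ge(\log n)^{150}$;
- graphs and digraphs with $d\ge n^{\alpha}$ and $\gamma\ge n^{-\alpha/51}$, for fixed $\alpha>0$.

To our knowledge, no polynomial-time sampler for Hamilton cycles was previously known for any class of sparse graphs defined by an eigenvalue bound. We have not optimised the exponent 50 or the running time. The theorem does not cover bipartite graphs or expanders of bounded degree.

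### 1.1 Related work

Zhang [21] gave sampling and counting algorithms for digraphs of minimum semidegree at least $\alpha n$, where $\alpha>3/4$. Kleer, Patel and Stroh [15] studied switch chains on the Hamilton cycles of dense graphs, and proved rapid mixing for dense monotone graphs. In expanders, Ebrahimnejad, Nagda and Oveis Gharan [7] showed how to sample perfect matchings. Krivelevich [16] determined the number of Hamilton cycles of sufficiently strong expanders up to a factor $(1+o(1))^n$.

Even the existence of Hamilton cycles in expanders is recent. Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [5] proved it when the ratio of the degree to the second singular value is a large constant. Bradač and Janzer [2] proved it under a hypothesis of the same form as ours, and Müyesser [19] weakened their degree bound to $C\gamma^{-6}(\log n)^3$. These results concern undirected graphs, and we do not use them.

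Several of our tools have earlier sources. Simulated tempering is due to Marinari and Parisi [17]. Gradually lowering the weight of non-edges, while learning normalising constants, is the strategy of Jerrum, Sinclair and Vigoda [14]. Guo, Tao and Chen [12] observed that an annealing algorithm need only transport each distribution to the next, rather than mix at every temperature. He, Jiang, Lei, Wang and Zhang [13] developed this for finite state spaces. Lemma 3.4 is a conductance argument of the same kind.

Removing defects in phases and double counting is the switching method of McKay and Wormald [18]. Greenhill [11] used it, with switches on more than two edges, to bound the number of defective states in a mixing proof, and Lemma 4.5 uses this technique. Granet and Joos [10] counted switches along alternating cycles by means of random walks, in dense expanders. Martingale estimates for self-avoiding walks, as in Lemma 4.3, appear in the work of Cuckler and Kahn [4]. The inclusion–exclusion in Lemma 3.2 is in the spirit of the lace expansion [3].

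## 2 The switch chain and simulated tempering

Fix $d$ and $\gamma$ as in Theorem 1.1, and say *expanding* for $(d,\gamma)$-expanding. The expanding matrices form a convex set which contains $J$ and is closed under transposition. Throughout, $n$ is sufficiently large and implicit constants are absolute. Put $\tau=\lceil10\gamma^{-1}\log n\rceil$, so that
$$n\ge d\ge\tau^{45},\qquad \tau\ge10\log n. \tag{1}$$

For doubly stochastic matrices $M_i$ we have $\prod M_i-J=\prod(M_i-J)$ and $\|M_i-J\|\le1$. Since $(1-\gamma)^\tau\le n^{-10}$, this gives the following fact for any expanding $P$.

**(M)** *If at least $\tau$ factors in a product of doubly stochastic matrices equal $P$ or $P^{\mathsf T}$, then every entry of the product is $(1\pm n^{-9})/n$.*

We identify a permutation $\pi$ with its set of arcs $(u,\pi(u))$. From now on a *cover* is a permutation of $[n]$ whose cycles all have length at least $2\tau$, and $\Omega$ is the set of covers. Let $Z=\sum_{\pi\in\Omega}w(\pi)$ and, when $Z>0$, let $\mu(\pi)=w(\pi)/Z$. For a set $F$ of arcs, put $\Omega_F=\{\pi\in\Omega:F\subseteq\pi\}$.

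Given $\pi$, define $Q_\pi(a,b)=P(a,\pi(b))$. This is the product of $P$ and a permutation matrix, so (M) applies to its powers. The *weight* of a vertex sequence $\mathbf u=(u_0,\dots,u_{m-1})$, with indices modulo $m$, is
$$W_\pi(\mathbf u)=\prod_iQ_\pi(u_i,u_{i+1}).$$
If the terms are distinct, then *switching* along $\mathbf u$ produces the permutation $\pi^{\mathbf u}$ which sends $u_i$ to $\pi(u_{i+1})$ and agrees with $\pi$ elsewhere. The sequence $\mathbf u^*=(u_0,u_{m-1},\dots,u_1)$ undoes the switch. Writing $\pi'=\pi^{\mathbf u}$, we have
$$w(\pi)W_\pi(\mathbf u)=w(\pi')W_{\pi'}(\mathbf u^*),\qquad \pi'(u^*_0)=\pi(u_1),\qquad \pi'(u^*_1)=\pi(u_0). \tag{2}$$

Vertices $x,y$ are *close* in $\pi$ if $y=\pi^j(x)$ for some $|j|<2\tau$. A sequence is *valid* for a cover $\pi$ if no two of its terms are close. Equivalently, its terms are distinct, and each path created by deleting the arcs $(u_i,\pi(u_i))$ has at least $2\tau$ vertices. These paths are the same for $\pi$ and $\pi^{\mathbf u}$. Hence if $\mathbf u$ is valid then $\pi^{\mathbf u}$ is a cover, and $\mathbf u^*$ is valid for it.

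Let $\ell=\tau^2+2$. To make a step of the *switch chain* from $\pi\in\Omega$, choose $u_0$ uniformly and run a walk $u_0,u_1,\dots,u_\ell$ with transition matrix $Q_\pi$. If $u_\ell=u_0$ and $\mathbf u=(u_0,\dots,u_{\ell-1})$ is valid, move to $\pi^{\mathbf u}$. Otherwise stay at $\pi$. A given valid sequence is used with probability $W_\pi(\mathbf u)/n$, so by (2) the chain is reversible with respect to $\mu$.

### 2.1 Conductance

Let $K$ be the transition matrix of a finite chain which is reversible with respect to a positive distribution $\nu$, and which holds with probability at least $1/2$ at every state. The flow out of a set $S$ is $q(S)=\sum_{x\in S,\,y\notin S}\nu(x)K(x,y)$, and $q(S)=q(S^c)$. The *conductance* $\Phi$ is the minimum of $q(S)/\nu(S)$ over sets with $0<\nu(S)\le1/2$. If $\Phi>0$, then the chain started at $x$ is within total variation distance $\varepsilon$ of $\nu$ after
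$$2\Phi^{-2}\bigl(\log(1/\nu(x))+\log(1/\varepsilon)\bigr) \tag{3}$$
steps; see Sinclair [20].

### 2.2 Defining the tempered chain

For $0\le t\le1$, the matrix $P_t=tP+(1-t)J$ is expanding. A subscript $t$ indicates that $P$ has been replaced by $P_t$. Note that $\mu_0$ is uniform on $\Omega$, and that $|\Omega|\ge(n-1)!$. Treating the cases $P(u,v)\ge1/n$ and $P(u,v)<1/n$ separately, we find that
$$\Bigl|\frac{\partial}{\partial t}\log P_t(u,v)\Bigr|\le n\qquad(0\le t\le1-1/n). \tag{4}$$

Let $\Delta=n^{-2}$, and call the multiples of $\Delta$ in $[0,1-1/n]$ *levels*. By (4), between consecutive levels $w_t(\pi)$ varies by a factor of at most $e$, and $\mu_t(\pi)$ by a factor of at most $e^2$.

Fix a level $t^*$, and suppose that we are given numbers $z_t\in[Z_t/2,\,2Z_t]$ for all levels $t\le t^*$. The *tempered chain* has states $(t,\pi)$, where $t\le t^*$ is a level and $\pi\in\Omega$. Let $\nu(t,\pi)$ be the distribution proportional to $w_t(\pi)/z_t$. The chain holds with probability $1/2$, and attempts each of the following moves with probability $1/8$.

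- Make one step of the switch chain for $P_t$.
- Propose $(t+\Delta,\pi)$, and accept by the Metropolis rule for $\nu$.
- Propose $(t-\Delta,\pi)$, and accept by the Metropolis rule for $\nu$.
- If $t=0$, choose a uniformly random permutation $\sigma$ and propose $(0,\sigma)$.

Proposals outside the state space are rejected. The chain is reversible with respect to $\nu$, and each level has probability at least $1/(4n^2)$ under $\nu$.

## 3 Analysing the chain

We do not bound the spectral gap of the switch chain. Instead we prove a Poincaré-type inequality against simple test functions, which is enough for tempering. Until Lemma 3.4, $P$ is any expanding matrix with $Z>0$.

A *query* to $\pi$ asks for $\pi(x)$ or $\pi^{-1}(x)$, for some vertex $x$. Let $\mathcal T_k$ be the convex hull of the functions $\Omega\to[-1,1]$ which can be computed by a decision tree making at most $k$ queries. Put $s=5\tau^3$.

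For the next two lemmas, fix a set $R$ of at most $\tau^5$ vertices and a vertex $u\notin R$. Write $\sum^u$ for a sum over sequences of length $\ell$ with $u_0=u$. Split the indices $2,\dots,\ell-1$ into $\tau$ consecutive *blocks* $I_1,\dots,I_\tau$, each of size $\tau$. Given a set $S$ of indices, say that $i\in S$ is *bad in $S$* if $u_i\in R$, or if $u_i$ is close to $u_j$ for some $j\in S\setminus\{i\}$.

**Lemma 3.1.** *Let $S$ be the set of indices outside one block. Let $H(\mathbf u,\pi)\in[-1,1]$ be determined by the vertices $\pi^j(u_i)$ with $i\in S$ and $|j|<2\tau$. Suppose that $H=0$ unless at least $m$ indices are bad in $S$. Then*
$$n\sum\nolimits^uW_\pi(\mathbf u)H(\mathbf u,\pi)=3\tau^{-12m}\bigl(h(\pi)+r(\pi)\bigr),$$
*where $h\in\mathcal T_s$ and $|r|\le n^{-9}$.*

*Proof.* Summing over the terms in the omitted block produces an entry of $Q_\pi^{\tau+1}$, which is $(1\pm n^{-9})/n$ by (M). The remaining factors of $W_\pi$ form a probability distribution. Under it, the terms $u_1,u_2,\dots$ before the block are a $Q_\pi$-walk from $u$, and the terms $u_{\ell-1},u_{\ell-2},\dots$ after the block are an independent $Q_\pi^{\mathsf T}$-walk from $u$. So the left side equals $\mathbb EH$, up to an error of at most $n^{-9}\,\mathbb E|H|$.

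We estimate $\mathbb EH$ by a randomised decision tree. Generate the terms one at a time, and after each term use queries to find all vertices close to it. A true step of the first walk from $a$ is made by drawing $v$ from row $a$ of $P$ and querying $\pi^{-1}(v)$. A true step of the second is made by drawing from column $\pi(a)$ of $P$.

At any stage, let $X$ consist of $R$ and all vertices close to the terms generated so far, so $|X|\le2\tau^5$. Let $p(x)\le1/d$ be the probability that a true step produces $x$. This can be found with at most one query. Choose the next term as follows.

- With probability $1/\ell$, choose $x$ uniformly from $X$ and record the factor $\ell|X|p(x)$. By (1), this factor is at most $\tau^{-36}$.
- Otherwise let $x$ be the result of a true step. Record the factor $(1-1/\ell)^{-1}$ if $x\notin X$, and $0$ if $x\in X$.

Output $H$ times the product of the recorded factors. The output has mean $\mathbb EH$, and its absolute value has mean $\mathbb E|H|$. At most $4\tau\ell\le s$ queries are made.

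Call a term a *hit* if it lies in $X$ when it is generated. The other terms are pairwise not close, and any bad one among them is close to a later term, which is a hit. No vertex is close to three vertices which are pairwise not close. Hence $m$ bad indices force at least $m/3$ hits, and the output has absolute value at most
$$(1-1/\ell)^{-(\ell-1)}\,\tau^{-36m/3}\le3\tau^{-12m}.$$
Therefore $\mathbb EH\in3\tau^{-12m}\,\mathcal T_s$ and $\mathbb E|H|\le3\tau^{-12m}$. ∎

The next lemma says that switches at $u$ replace $\pi(u)$ by a fresh sample from row $u$ of $P$. The error is small, and apart from a negligible term it is again computed by shallow decision trees.

**Lemma 3.2.** *Let $\varphi:[n]\to[-1,1]$, and put $D=\varphi(\pi(u_0))-\varphi(\pi(u_1))$. Let $\chi$ indicate that $\mathbf u$ is valid for $\pi$ and avoids $R$. Then*
$$n\sum\nolimits^uW_\pi(\mathbf u)\,\chi D=\varphi(\pi(u))-\sum_vP(u,v)\varphi(v)+\tau^{-6}h(\pi)+r(\pi),$$
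*where $h\in\mathcal T_s$ and $|r|\le3n^{-9}$.*

*Proof.* For $B\subseteq[\tau]$, let $S_B=\{0,1\}\cup\bigcup_{j\in B}I_j$, and let $\chi_B$ indicate that no index is bad in $S_B$. Put $\psi_B=\sum_{B'\subseteq B}(-1)^{|B\setminus B'|}\chi_{B'}$. By Möbius inversion,
$$\chi=1+(\chi_\varnothing-1)+\sum_{B\ne\varnothing}\psi_B .$$
Clearly $|\psi_B|\le2^{|B|}$. If some block $I_j$ with $j\in B$ contains no index which is bad in $S_B$, then the terms $B'$ and $B'\cup\{j\}$ cancel in pairs, and $\psi_B=0$. We now multiply by $nW_\pi D$ and sum.

For the term $1$, sum over $u_2,\dots,u_{\ell-1}$ and apply (M). The contribution is $\varphi(\pi(u))-\sum_vP(u,v)\varphi(v)$, with error at most $2n^{-9}$.

Apply Lemma 3.1 to $(\chi_\varnothing-1)D/2$ with $m=1$. For $\varnothing\ne B\ne[\tau]$, apply it to $\psi_BD/2^{|B|+1}$ with $m=|B|$, omitting a block outside $B$. The resulting coefficients sum to at most
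$$6\tau^{-12}+6\bigl((1+2\tau^{-12})^\tau-1\bigr)\le\tau^{-6}.$$
Since $\mathcal T_s$ is convex and contains $0$, these terms contribute $\tau^{-6}h$ for some $h\in\mathcal T_s$, with error at most $\tau^{-6}n^{-9}$.

Finally suppose that $\psi_{[\tau]}\ne0$. Choose a bad index $i$ in each of $I_3,\dots,I_\tau$. If $u_i\notin R$, also choose a witness, meaning another index whose term is close to $u_i$. One of $I_1,I_2$ contains the witnesses of at most half of the chosen indices. So at least $\tau/3$ indices remain bad when that block is omitted. Applying Lemma 3.1 to the indicators of these two events shows that $\psi_{[\tau]}$ contributes at most $2^{\tau+1}\cdot12\,\tau^{-4\tau}\le n^{-10}$ in absolute value. ∎

For $g:\Omega\to\mathbb R$, define
$$\mathcal E(g)=\sum_{\pi\in\Omega}\mu(\pi)\sum_{\mathbf u}W_\pi(\mathbf u)\,|g(\pi)-g(\pi^{\mathbf u})|,$$
where $\mathbf u$ ranges over the valid sequences of length $\ell$.

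**Lemma 3.3.** *If $\mathbb E_\mu g=0$ and $f\in\mathcal T_1$, then*
$$|\mathbb E_\mu(gf)|\le n^2\,\mathcal E(g)+n^{-8}\,\mathbb E_\mu|g|.$$

*Proof.* Let $a_k=\max_{f\in\mathcal T_k}|\mathbb E_\mu(gf)|$. This is nondecreasing in $k$, with $a_0=0$ and $a_k\le\mathbb E_\mu|g|$. Put $\beta=n\mathcal E(g)+3n^{-9}\mathbb E_\mu|g|$. We claim that
$$a_k\le a_{k-1}+\beta+\tau^{-6}a_{k+s}\qquad(1\le k\le\tau^5). \tag{5}$$

It suffices to consider a function $f$ computed by one tree of depth at most $k$. The first $k-1$ queries partition $\Omega$ into sets $\Omega_F$ with $|F|<k$. On each part, $f$ is constant, or equals $\varphi(\pi(u))$ where $u$ is not the tail of an arc of $F$, or equals $\varphi(\pi^{-1}(v))$ where $v$ is not a head.

In the second case, let $R$ be the set of tails of $F$, and let $f_F(\pi)$ be the left side of Lemma 3.2. The map $(\pi,\mathbf u)\mapsto(\pi^{\mathbf u},\mathbf u^*)$ is an involution on the pairs with $\pi\in\Omega_F$, $u_0=u$ and $\chi=1$. By (2), it preserves $\mu W$ and changes the sign of $D$. Therefore
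$$\sum_{\pi\in\Omega_F}\mu(\pi)g(\pi)f_F(\pi)=\frac n2\sum_{\pi\in\Omega_F}\mu(\pi)\sum\nolimits^uW_\pi(\mathbf u)\,\chi D\,\bigl(g(\pi)-g(\pi^{\mathbf u})\bigr).$$
In absolute value, this is at most $n$ times the contribution of $\Omega_F$ to $\mathcal E(g)$.

The third case reduces to the second on replacing $(P,\pi)$ by $(P^{\mathsf T},\pi^{-1})$. Indeed, switching $\pi$ along $\mathbf u$ corresponds to switching $\pi^{-1}$ along $(\pi(u_0),\pi(u_{\ell-1}),\dots,\pi(u_1))$, and this correspondence preserves weight and validity. In the first case put $f_F=0$.

Lemma 3.2 now gives
$$f=f'+\sum_F\mathbf 1_{\Omega_F}f_F-\tau^{-6}h-r .$$
Here $f'$ is constant on each part and lies in $\mathcal T_{k-1}$. Also $|r|\le3n^{-9}$, and $h\in\mathcal T_{k+s}$, since we can first identify the part and then use its own trees. This proves (5).

Summing (5) gives $a_k\le\tau^5\beta+\tau^{-1}a_{k+s}$ for $k\le\tau^5$. Apply this with $k=1,\,1+s,\dots,1+(\tau-1)s$ to obtain
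$$a_1\le2\tau^5\beta+\tau^{-\tau}\,\mathbb E_\mu|g|.$$
The lemma follows from (1). ∎

**Lemma 3.4.** *The conductance of the tempered chain is at least $cn^{-7}$, for an absolute constant $c>0$.*

*Proof.* Let $A\subseteq\Omega$. By (4), the function $\frac{\partial}{\partial t}\log w_t$ belongs to $n^2\mathcal T_1$. The derivative of $\mu_t(A)$ is the covariance of this function with $\mathbf 1_A$. So Lemma 3.3, applied to $P_t$ and $g=\mathbf 1_A-\mu_t(A)$, gives
$$\Bigl|\frac{\partial}{\partial t}\mu_t(A)\Bigr|\le n^4\mathcal E_t(\mathbf 1_A)+2n^{-6}\mu_t(A).$$
Between consecutive levels, $\mu_t(A)$ and each term of $\mathcal E_t$ vary by a factor of at most $e^3$, by (4). Integrating,
$$|\mu_{t+\Delta}(A)-\mu_t(A)|\le e^3n^2\mathcal E_t(\mathbf 1_A)+n^{-7}\mu_t(A). \tag{6}$$

Now let $S$ be a set of states and put $q=q(S)$. Let $A_t=\{\pi:(t,\pi)\in S\}$ and $x_t=\mu_t(A_t)$. Replacing $S$ by its complement if necessary, assume that $x_0\le1/2$. Each level has probability at least $1/(4n^2)$. So the flows due to switches, to changes of level and to resampling at level $0$ give, respectively,
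$$\mathcal E_t(\mathbf 1_{A_t})\le64n^3q,\qquad \mu_{t+\Delta}(A_t\,\triangle\,A_{t+\Delta})\le32e^2n^2q,\qquad x_0(1-x_0)\le32n^3q .$$
With (6), these imply that $x_0\le64n^3q$ and
$$x_{t+\Delta}\le(1+n^{-7})x_t+O(n^5q).$$
There are at most $n^2$ levels, so $x_t=O(n^7q)$ for every $t$. Hence $\nu(S)=O(n^7q)$. ∎

## 4 Counting the connected covers

In this section $P$ is any expanding matrix with $Z>0$. Write $P(x,X)=\sum_{y\in X}P(x,y)$, and define $P(X,x)$ similarly. A set $X$ of vertices is *$\theta$-light* if $P(x,X)\le\theta$ and $P(X,x)\le\theta$ for every vertex $x$. A path, or a set of arcs, is $\theta$-light if its vertex set is. For matrices, write $\langle M,M'\rangle=\sum_{a,b}M(a,b)M'(a,b)$.

**Lemma 4.1.** *Fix a permutation $\pi$, a vertex $u$ and an integer $m\ge3\tau$. Consider the sequences of length $m$ with $u_0=u$, weighted by $W_\pi$.*

1. *Their total weight is $(1\pm n^{-9})/n$. For each $v$, those with $\pi(u_1)=v$ have weight $(1\pm n^{-9})P(u,v)/n$.*
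2. *If $X$ and $\pi(X)$ are $\theta$-light and $0<i<m$, then those with $u_i\in X$ have weight at most $2\theta/n$.*
3. *Let $\sim$ be a symmetric relation such that every set $X_x=\{y:y\sim x\}$, and its image $\pi(X_x)$, is $\theta$-light. If $0\le i<j<m$, then those with $u_i\sim u_j$ have weight at most $2\theta/n$.*

*Proof.* Part 1 follows from (M). For the other parts, the index $0$ and the specified indices cut the cyclic sequence into at most three stretches. One of these has at least $\tau$ steps, and summing over its interior gives a factor of at most $2/n$. What remains is the law of a $Q_\pi$-walk and an independent $Q_\pi^{\mathsf T}$-walk from $u$. If $X$ and $\pi(X)$ are $\theta$-light, then a step of either walk lands in $X$ with probability at most $\theta$. Apply this to the step which generates the last of the specified terms. ∎

**Lemma 4.2.** *Let $\tau^{-20}\le\theta\le\tau^{-2}$, and let $F$ be a $\theta$-light set of arcs with $\mu(\Omega_F)>0$. If $u$ is not a tail of $F$, then for every $v$,*
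$$\mu\bigl(\pi(u)=v\mid\Omega_F\bigr)\le(1+O(\tau\theta))\,P(u,v).$$

*Proof.* For $\pi\in\Omega_F$, consider the valid sequences of length $3\tau$ which start at $u$ and avoid the tails of $F$. The vertices close to a given vertex form a $(4\tau/d)$-light set, as do their images. So by Lemma 4.1 these sequences have total weight at least
$$\bigl(1-n^{-9}-O(\tau\theta+\tau^3/d)\bigr)/n=(1-O(\tau\theta))/n.$$
If $\pi(u)=v$, then switching along such a sequence gives $\pi'\in\Omega_F$ with $\pi'(u_1^*)=v$. For fixed $\pi'$, the sequences $\mathbf u^*$ with this property have weight at most $(1+n^{-9})P(u,v)/n$. Double counting with (2) completes the proof. ∎

It follows that a path in a random cover behaves like a random walk, for as long as it remains light.

**Lemma 4.3.** *Let $L$ be an integer and put $\rho=L/n$. Suppose that*
$$\tau^{-9}\le\xi\le1,\qquad \tau^{-18}\le\rho\le\xi\tau^{-3}.$$
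*Let $F$ be a $\xi\tau^{-3}$-light set of arcs with $\mu(\Omega_F)>0$, and fix a vertex $x_0$ not incident with $F$. Choose $\pi$ from $\mu(\cdot\mid\Omega_F)$ and put $x_j=\pi^j(x_0)$. Let $T\le L$ be maximal such that $x_0,\dots,x_T$ are distinct and not incident with $F$.*

*Let $M_0,\dots,M_{L-1}$ be matrices with entries in $[0,1/d]$ and $\langle M_j,P\rangle\le1$. Suppose that $M_j$ is determined by $x_0,\dots,x_{j-\tau}$, and is nonrandom for $j<\tau$. Then with probability at least $1-e^{-\tau^6}$, the set $\{x_0,\dots,x_T\}$ is $(1+\xi)\rho$-light and*
$$\sum_{j<T}M_j(x_j,x_{j+1})\le(1+\xi)\rho .$$
*Furthermore, if $F=\varnothing$ and $2\tau\le k\le L$, then $x_0$ lies on a cycle of length $k$ with probability at most $3/n$.*

*Proof.* Let $G_j$ be the event that $x_0,\dots,x_j$ are distinct, are not incident with $F$, and form a $2\rho$-light set. These events are decreasing. On $G_j$, we may apply Lemma 4.2 to $F$ together with the path $x_0\dots x_j$, taking $\theta=3\xi\tau^{-3}$. Doing this for $\tau+1$ consecutive steps and using (M), we obtain, for $j\ge\tau$,
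$$\Pr\bigl(G_j,\ x_j=a,\ x_{j+1}=b\mid x_0,\dots,x_{j-\tau}\bigr)\le(1+O(\xi/\tau))\,P^\tau(x_{j-\tau},a)P(a,b)\le\Bigl(1+\frac\xi4\Bigr)\frac{P(a,b)}n. \tag{7}$$
So $Y_j=\mathbf 1_{G_j}M_j(x_j,x_{j+1})$ has mean at most $(1+\xi/4)/n$, given $x_0,\dots,x_{j-\tau}$.

We use the Chernoff bound for adapted variables in $[0,1/d]$. It states that if their conditional means always sum to at most $\lambda$, then their sum exceeds $(1+a)\lambda$ with probability at most $\exp(-a^2\lambda d/3)$, for $0<a\le1$.

Split the indices $\tau\le j<L$ into residue classes modulo $\tau+1$, each of size at most $L/(\tau+1)$. Apply the bound to each class, with $a=\xi/4$ and $\lambda=(1+\xi/4)\rho/(\tau+1)$. By (1), the exponent has order at least $\tau^8$. The first $\tau$ variables contribute at most $\tau/d=o(\xi\rho)$. Hence
$$\sum_{j<L}Y_j\le(1+2\xi/3)\rho \tag{8}$$
with probability at least $1-e^{-\tau^7}$.

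With probability at least $1-e^{-\tau^6}$, inequality (8) holds for the given matrices and also for the $2n$ constant choices $M_j(a,b)=P(x,b)$ and $M_j(a,b)=P(b,x)$, where $x\in[n]$. Suppose that it does. If $j\le T$ and $G_0,\dots,G_{j-1}$ hold, then $\{x_0,\dots,x_j\}$ is light with parameter $1/d+(1+2\xi/3)\rho\le(1+\xi)\rho$, so $G_j$ holds. By induction $G_T$ holds, and the first assertion follows.

For the last assertion, a cycle of length $k$ through $x_0$ has $T=k-1$. So outside an event of probability $e^{-\tau^6}$, it implies $G_{k-1}$ and $x_k=x_0$. By (7), this has probability at most $2/n$. ∎

We also need a classical fact about products of cycles. Exact formulae are given by Boccara [1], but a bound is enough here.

**Lemma 4.4.** *Let $\sigma$ be an even permutation of $m\ge2$ points, and let $c$ be a uniformly random $m$-cycle. Then $\sigma c$ is an $m$-cycle with probability at least $1/(m-1)$.*

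*Proof.* Assign the values of $c$ in a fixed order, keeping the partial maps $c$ and $\sigma c$ acyclic. Suppose that $k\ge3$ values remain to be assigned. Of the $k$ available images, one closes a cycle of $c$ and one closes a cycle of $\sigma c$, leaving at least $k-2$ choices.

When two values remain, complete $c$ to an $m$-cycle. Then $\sigma c$ has at most two cycles and has the same sign as $c$, so it has exactly one. This produces at least $(m-2)!$ of the $(m-1)!$ possible cycles $c$. ∎

**Lemma 4.5.** *If $P$ is expanding and $Z>0$, then $\operatorname{ham}(P)\ge n^{-17}Z$.*

*Proof.* Put
$$L_1=\lfloor n/(2\tau^3)\rfloor,\qquad L_2=\lfloor n/\tau^{17}\rfloor,\qquad \rho=L_2/n,\qquad \xi=\tau^{-9}.$$
Call a cycle *short* if its length is at most $L_1$, and *long* otherwise. We first record some properties held by almost all covers. Phase 1 then removes the short cycles, one per switch, and Phase 2 merges all the long cycles with a single switch.

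**Typical covers.** Define
$$\Lambda(\pi)=\sum_{(u,k)}\frac{P(u,\pi^{1-k}(u))}{k},$$
summed over the pairs such that $2\tau\le k\le L_1$ and $u$ lies on a cycle of length at least $k+L_1$. For fixed $u$ the vertices $\pi^{1-k}(u)$ are distinct, so $\Lambda\le n$ always. Say that $\pi$ is *typical* if the following hold.

- **(T1)** Every path in $\pi$ with at most $2L_1$ arcs is $2\tau^{-3}$-light.
- **(T2)** $\Lambda(\pi)\le4\log n$.
- **(T3)** Every path in $\pi$ with $L_2$ arcs is $2\tau^{-17}$-light.
- **(T4)** For $m\in\{\tau^4,\tau^4+1\}$, any $m$ vertex-disjoint paths in $\pi$ with $L_2$ arcs each, with adjacency matrices $A_1,\dots,A_m$, satisfy
$$\operatorname{tr}(A_1^{\mathsf T}P\cdots A_m^{\mathsf T}P)\le(1+\xi)^{m+1}\rho^m .$$

We show that the probability $\zeta$ of being atypical is at most $e^{-\tau^5}$.

Apply Lemma 4.3 from every starting vertex, with $F=\varnothing$, $L=2L_1$, the value $1$ in place of $\xi$, and
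$$M_j(a,b)=\frac1{\log n}\sum_{k=2\tau}^{\min(L_1,\,j+2)}\frac{P(b,x_{j+2-k})}{k}.$$
Except with probability $ne^{-\tau^6}$, this gives (T1) and bounds each of the $n$ sums $\sum_{j<T}M_j(x_j,x_{j+1})$ by $4L_1/n$. The term $(u,k)$ of $\Lambda$ occurs in the sum for $x_0=\pi^{-i}(u)$ whenever $k-1\le i\le k+L_1-1$. Adding the $n$ sums gives $L_1\Lambda/\log n\le4L_1$, which is (T2).

Applying Lemma 4.3 with $L=L_2$ gives (T3), with the same failure probability.

For (T4), fix $m$ starting vertices and reveal their paths in turn. Stop if a path closes up or meets an earlier one, since then there is nothing to prove for these starting vertices. Put
$$X_j=\operatorname{tr}\bigl(A_1^{\mathsf T}P\cdots A_j^{\mathsf T}P\,(\rho P^{\mathsf T}P)^{m-j}\bigr).$$
By (M), $X_0\le(1+\xi)\rho^m$. Suppose that the first $j-1$ paths are each $(1+\xi)\rho$-light, and that $X_{j-1}\le(1+\xi)^j\rho^m$. The matrix
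$$B=(\rho PP^{\mathsf T})^{m-j}\,(PA_1^{\mathsf T})\cdots(PA_{j-1}^{\mathsf T})\,P$$
satisfies $X_j=\langle B,A_j\rangle$ and $X_{j-1}=\rho\langle B,P\rangle$. Each $PA_i^{\mathsf T}$ with $i<j$ has row sums at most $(1+\xi)\rho$. Therefore
$$M=\frac{B}{(1+\xi)^j\rho^{m-1}}$$
has entries at most $1/d$, and $\langle M,P\rangle\le1$.

The earlier paths together are $\tau^{-12}$-light. So Lemma 4.3 applies, with these paths as $F$ and with the constant matrix $M$. Except with probability $e^{-\tau^6}$, either we stop, or the $j$th path is $(1+\xi)\rho$-light and $X_j\le(1+\xi)^{j+1}\rho^m$. Take a union bound over $m$, $j$ and the $n^m\le e^{\tau^5/5}$ choices of starting vertices. This gives $\zeta\le e^{-\tau^5}$.

**Phase 1.** Let $p_j$ be the probability that $\pi$ has exactly $j$ short cycles. By the last assertion of Lemma 4.3, the expected number of short cycles is at most $\sum_{k=2\tau}^{L_1}3/k\le3\log n$. Markov's inequality and (1) give
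$$p_0+p_1+\dots+p_\tau\ge0.7. \tag{9}$$

Let $\pi$ be typical with $j$ short cycles, where $1\le j\le\tau$. Consider the sequences $\mathbf u$ of length $3\tau$ such that:

- $u_0$ lies on a short cycle;
- every other term lies on a long cycle;
- no term equals $\pi^a$ of another term, for any $|a|\le L_1$.

By (T1), the union of the short cycles is $2\tau^{-2}$-light. So by Lemma 4.1 and (T1), for each choice of $u_0$ these sequences have weight at least $(1-O(1/\tau))/n\ge1/(2n)$. Count each sequence with weight $W_\pi(\mathbf u)/k$, where $k$ is the length of the cycle through $u_0$. The total is then at least $j/(2n)$.

Deleting the arcs $(u_i,\pi(u_i))$ creates one path with $k$ vertices, running from $\pi(u_0)$ to $u_0$. Every other path created has more than $L_1$ vertices. Hence $\pi'=\pi^{\mathbf u}$ is a cover with exactly $j-1$ short cycles, in which $u_0$ lies on a cycle of length at least $k+L_1$. Moreover,
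$$\pi'(u_1^*)=\pi(u_0)=(\pi')^{1-k}(u_0).$$
By Lemma 4.1(1), the reverse sequences for a given $\pi'$, counted with the same factor $1/k$, have total weight at most $2\Lambda(\pi')/n$. Double counting with (2) gives
$$\frac j{2n}(p_j-\zeta)\le\frac2n\bigl(4p_{j-1}\log n+n\zeta\bigr).$$

Thus $p_j\le(\lambda/j)p_{j-1}+5n\zeta$, where $\lambda=16\log n$. By induction, $p_j\le p_0\lambda^j/j!+5n\zeta e^\lambda$. Substituting into (9) gives $0.7\le n^{16}(p_0+5\tau n\zeta)$, and so
$$p_0-\zeta\ge\tfrac12n^{-16}. \tag{10}$$

**Phase 2.** Let $\pi$ be typical with no short cycles. It has $r<2\tau^3$ cycles, each longer than $n/(2\tau^3)$. Choose $m\in\{\tau^4,\tau^4+1\}$ with $m\equiv r\pmod2$.

In each cycle, choose as many vertex-disjoint paths with $L_2$ arcs as possible. Call the set of $L_2$ tails of such a path an *interval*. There are at most $1/\rho$ intervals, and each cycle contains at least a fraction $1/(3\tau^3)$ of them. At most $rL_2+n/L_2\le3\tau^{-14}n$ vertices lie in no interval.

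By Lemma 4.1, the sequences of length $m$ have total weight at least $1-n^{-9}$. Those with a term in no interval have weight $O(m\tau^{-14})$, by part 1 and rotation of the indices. Those with two terms in the same interval have weight $O(m^2\tau^{-17})$, by part 3 and (T3). Every other sequence has a *type*, namely the list of $m$ distinct intervals containing its terms. So the sequences which have a type have total weight $1-O(\tau^{-9})$.

There are at most $\rho^{-m}$ types. The total weight of the sequences of one type is exactly the trace in (T4).

Given such a sequence, let $c$ be the cycle $u_i\mapsto u_{i+1}$ on $U=\{u_0,\dots,u_{m-1}\}$, and let $\sigma$ be the first-return map of $\pi$ to $U$. The first-return map of $\pi^{\mathbf u}$ to $U$ is $\sigma c$. Hence $\pi^{\mathbf u}$ is an $n$-cycle if and only if $U$ meets every cycle of $\pi$ and $\sigma c$ is an $m$-cycle. This condition depends only on the type, and we call a type *good* if it holds.

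A uniformly random type misses some cycle of $\pi$ with probability at most $2\tau^3e^{-\tau/3}\le1/2$. Condition on its unordered set of intervals, assuming that this set meets every cycle, and fix one vertex in each interval. Then $\sigma$ has $r$ cycles, so it is even, while $c$ is a uniformly random $m$-cycle. By Lemma 4.4, at least a fraction $1/(2m)$ of all types are good.

By (T4), the types which are not good have total weight at most
$$(1+\xi)^{m+1}\Bigl(1-\frac1{2m}\Bigr)\le1-\frac1{2m}+O(\tau^{-5}).$$
Hence the switches which turn $\pi$ into an $n$-cycle have total weight at least $1/(3m)$.

**Consolidation.** From any fixed $n$-cycle, all sequences of length $\tau^4$ or $\tau^4+1$ together have weight at most $3$, by Lemma 4.1(1). Double counting the switches of Phase 2 with (2), and then applying (10), gives
$$3\,\frac{\operatorname{ham}(P)}Z\ge\frac{p_0-\zeta}{3(\tau^4+1)}\ge\frac{n^{-16}}{6(\tau^4+1)}.$$
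The lemma follows from (1). ∎

It remains to assemble the algorithm.

*Proof of Theorem 1.1.* Let $b=1-1/n$ be the highest level. For $t<1$ the matrix $P_t$ is positive, so $Z_t>0$. Lemma 4.2 with $F=\varnothing$ gives $\mu_t(\pi(u)=v)\le2P_t(u,v)$. Therefore
$$\frac{\partial}{\partial t}\log Z_t=\sum_{u,v}\mu_t(\pi(u)=v)\,\frac{P(u,v)-1/n}{P_t(u,v)}\ge-2n .$$
By continuity, $Z_1\ge e^{-2}Z_b>0$. Lemma 4.5 now yields
$$\operatorname{ham}(P)\ge e^{-2}n^{-17}Z_b>0. \tag{11}$$

Suppose that suitable numbers $z_t$ are known for all levels $t\le t^*$. Start the tempered chain at level $0$ from any $n$-cycle. This state has stationary probability at least $1/(4n^2\,n!)$. By Lemma 3.4 and (3), the chain is within distance $\eta$ of $\nu$ after $O(n^{14}(n\log n+\log(1/\eta)))$ steps. Level $t^*$ has probability at least $1/(4n^2)$ under $\nu$. So by repeating independent runs until one ends at level $t^*$, we can sample from $\mu_{t^*}$ to any accuracy $\eta$, in time polynomial in the input size and $\log(1/\eta)$.

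The numbers $z_t$ are found one level at a time. First estimate $Z_0=|\Omega|n^{-n}$ by testing uniformly random permutations, at least a fraction $1/n$ of which are covers. Then use
$$Z_{t+\Delta}/Z_t=\mathbb E_{\mu_t}(w_{t+\Delta}/w_t),$$
where the random variable lies in $[1/e,e]$. Let $0<\alpha\le1/2$. By Hoeffding's inequality, a number of samples polynomial in $n$, $1/\alpha$ and $\log(1/\eta)$ estimates $Z_0$ and all these ratios with relative error at most $\alpha/(4n^2)$, except with probability $\eta$. Their products give $z_t=(1\pm\alpha)Z_t$ at every level.

Now draw $\pi$ from $\mu_b$. Reject it unless it is an $n$-cycle, and in that case accept it with probability
$$\prod_u\frac{b\,P(u,\pi(u))}{P_b(u,\pi(u))}\le1 .$$
Each $n$-cycle $\pi$ is drawn and accepted with probability $b^nw(\pi)/Z_b$, so an accepted sample has the required distribution. By (11), a trial succeeds with probability
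$$p=b^n\operatorname{ham}(P)/Z_b\ge n^{-17}/30 .$$

For part 1, take $\alpha=1/2$ and make $O(n^{17}\log(2/\varepsilon))$ trials. Return the first accepted cycle, or report failure if there is none. Every loop can be cut off after polynomially many steps, and each sampling error can be made smaller than $\varepsilon$ by any polynomial factor. So the total variation error, including the failure probability, is at most $\varepsilon$.

For part 2, take $\alpha=\varepsilon/4$. Estimate $p$ within a factor $1\pm\varepsilon/4$ from $O(n^{17}\varepsilon^{-2})$ trials, and multiply the estimate by $z_b/b^n$. ∎
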